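\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\CO}{\mathcal O}
\newcommand{\CL}{\mathcal L}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Ob}{\mathrm{Ob}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\Res}{Res}

\begin{document}
\title[Mukai--Petri divisors in genus 23 and 27]{On Mukai--Petri divisors and the slope of the moduli space of curves in genus 23 and 27}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct effective divisors of slope less than $6.28$ on $\Mbar_{23}$ and less than $6.19$ on $\Mbar_{27}$. In particular, the Harris--Morrison slope conjecture fails in genus $27$. The divisors come from rank two bundles with canonical determinant and many sections. We compute their classes by wall-crossing over a family of nodal curves, together with Hecke modifications on the compactified Jacobian. Their effectivity follows from a positivity property of the cokernel of the dual Petri map.
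\end{abstract}
\maketitle

\section{Introduction}

Let $\Mbar_g$ be the moduli space of stable complex curves of genus $g$. The closure of an effective divisor on $\mathcal M_g$ has class $a\lambda-\sum_i b_i\delta_i$ with $a,b_i\geq0$, and its slope is $a/\min_i b_i$. The infimum $s_g$ of these slopes is unknown for all but a few $g$. Brill--Noether divisors have slope $6+12/(g+1)$ \cite{EH1}, and Harris--Morrison \cite{HMo} conjectured that no divisor does better.

Farkas--Popa \cite{FP} found a counterexample in genus $10$, and syzygies give further ones along certain sequences of genera \cite{F1,FR}. Farkas--Jensen--Payne \cite{FJP1} proved that $\Mbar_{22}$ and $\Mbar_{23}$ are of general type; their divisor in genus $23$ has slope $6.473\ldots$. Bakker--Grushevsky \cite{BG} showed that $s_g$ has order $(\log g)^{-2}$ as $g\to\infty$.

In low genus, recent progress has come from rank two Brill--Noether theory \cite{BF,Muk}. If $k(k+1)/2=3g-3$, a general curve has finitely many stable rank two bundles $E$ with canonical determinant and $k$ sections. The curves for which some Petri map
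\[\mu_E\colon\Sym^2H^0(E)\to H^0(\Sym^2E),\qquad h^0(E)\geq k,\]
is not injective form the \emph{Mukai--Petri locus}. It was introduced, and studied in genus $13$, by Farkas--Jensen--Payne \cite{FJP2}. Farkas \cite{F2} computed its class in genus $16$, and used related divisors to prove that $\Mbar_{19}$, $\Mbar_{20}$ and $\Mbar_{21}$ are of general type. These two papers are the closest to ours. We treat the next two solutions of $k(k+1)/2=3g-3$.

\subsection{Main results}

\begin{thm}\label{A}
We have
\[s_{23}\leq\frac{746682}{118915}=6.2791\ldots\qquad\text{and}\qquad s_{27}<6.1892.\]
In particular, the slope conjecture is false in genus $27$.
\end{thm}

To our knowledge, the best previous bounds were $6.473\ldots$ and the Brill--Noether slope $45/7=6.428\ldots$. Theorem \ref{A} is a consequence of the following.

\begin{thm}\label{B}
A general curve of genus $23$ (resp.\ $27$) has exactly $11268$ (resp.\ $2461619$) stable rank two bundles with canonical determinant and $11$ (resp.\ $12$) sections. On the moduli space of irreducible stable curves, the class
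\[1493364\,\lambda-237830\,\delta_0\qquad(\text{resp. }483025798\,\lambda-78124614\,\delta_0)\]
is represented by an effective $\BQ$-divisor supported on the closure of the Mukai--Petri locus and on $\Delta_0$.
\end{thm}

\begin{remark}
These are upper bounds in two genera. We do not determine $s_{23}$ or $s_{27}$, and we do not settle the slope conjecture in the other genera where it is open.
\end{remark}

\subsection{Ingredients of the proof}

A virtual divisor class can fail to be effective if the Brill--Noether locus has excess dimension over a divisor of $\mathcal M_g$. In Section \ref{sec:eff} we show that excess components contribute non-negatively, by applying Fulton--Lazarsfeld positivity to the obstruction sheaf.

To compute the class, in Section \ref{sec:wc} we run Thaddeus' flips \cite{Th1} over a base which includes nodal curves. Each wall contributes an integral over a compactified Jacobian. These integrals are determined in Section \ref{sec:jac} from a vanishing statement, proved by Hecke modifications and induction on the Chern degree. Related vanishing results are due to Polishchuk \cite{Pol} for Jacobians, Maulik--Shen--Yin \cite{MSY} for compactified Jacobians, and Moreira \cite{Mor} for parabolic bundles. The outcome is a finite sum of residues, evaluated in Section \ref{sec:eval}.

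Throughout, $(g,k)$ is $(23,11)$ or $(27,12)$, and Chow groups have rational coefficients.

\section{Preliminaries on bundles with canonical determinant}

We will use the following theorem of Teixidor i Bigas \cite{Te}: \emph{on a general curve of any genus, $\mu_E$ is injective for every semistable rank two bundle $E$ with canonical determinant.}

\subsection{The base}

Let $S\subset\Mbar_g$ be the open substack of irreducible curves $C$ with at most one node such that:
\begin{enumerate}
\item[(a)] $h^0(L)h^1(L)\leq g+1$ for every rank one torsion-free sheaf $L$ on $C$;
\item[(b)] if $C$ is nodal, its normalization has no semistable rank two bundle with canonical determinant and $k$ sections.
\end{enumerate}
The complement of $S$ among irreducible curves has codimension at least $2$. Indeed, (a) fails on $\mathcal M_g$ in codimension at least $2$ \cite{EH2}, and it holds for a general nodal curve \cite{GH}. Condition (b) holds generically by \cite{Te}, since $k(k+1)/2>3(g-1)-3$.

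Let $S_1\to S$ be the smooth locus of the universal curve. Over $S_1$ we have a curve $f\colon\mathcal C\to S_1$ with a section $\sigma$. We write $\omega$ for the relative dualizing sheaf and for its class, and put
\[\psi=\sigma^*\omega,\qquad\delta=\delta_0,\qquad\kappa=f_*\omega^2=12\lambda-\delta.\]
The classes $\kappa,\delta,\psi$ are a basis of $A^1(S_1)$ \cite{AC}. Hence a class pulled back from $A^1(S)$ may be computed modulo $\psi$.

\subsection{Symplectic sheaves}\label{sec:sympl}

Put $E^D=\mathcal Hom(E,\omega)$. A \emph{symplectic sheaf} is a rank two torsion-free sheaf $E$ with an alternating isomorphism $E\simeq E^D$. On a nodal curve it is either locally free, or the direct image of a bundle with canonical determinant on the normalization. In the second case, its deformation space is formally smooth over the space of $2\times2$ matrices $X$, and the node is smoothed by $\det X$ \cite{Fal}. So the stack $\mathfrak B$ of symplectic sheaves on fibres of $f$ is smooth.

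If $E$ is torsion-free of rank two and $\chi(E)=0$, a non-zero alternating map $E\to E^D$ is injective, hence bijective. It is therefore unique up to scalar, and its existence is a closed condition. Thus the moduli spaces of semistable symplectic sheaves or pairs are closed in the usual ones, and are projective over $S_1$. Every stable object has the automorphism $-1$. We write $\pi_*$ for \emph{twice} the stack-theoretic pushforward to $S_1$.

\begin{lemma}\label{lem:basic}
Let $E$ be a semistable symplectic sheaf on $C\in S$ with $h^0(E)\geq k$. Then $E$ is stable and locally free. Moreover, linearly independent sections of a rank one subsheaf $L\subset E$ satisfy no quadratic relation.
\end{lemma}
\begin{proof}
Local freeness follows from (b). If $E$ is not stable, it is an extension of $L^D$ by $L$ with $\chi(L)=0$. Then (a) gives $h^0(E)\leq2h^0(L)\leq10$, a contradiction.

For any $L\subset E$ we now have $\chi(L)<0$, so $h^0(L)\leq4$ by (a). A quadratic relation therefore has the form $s_1s_2=s_3s_4$, where $s_3/s_1$ and $s_4/s_1$ are non-constant and possibly equal. By (a), each of these functions has degree at least $(g-1)/2$ on the normalization. The $s_i$ then generate a line bundle of degree at least $g-1$ there, contradicting $\deg L\leq g-2$.
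\end{proof}

\subsection{The Brill--Noether locus}\label{sec:BN}

For odd $j$, define classes on $\mathfrak B$ by
\[p_j=-\tfrac12\,j!\,\ch_j(Rf_*E).\]
The class $2p_1$ is the theta class. It is ample on the moduli space of semistable sheaves with canonical determinant on each fibre; see \cite{NR} for the nodal case.

Let $G\to S_1$ parametrize a stable symplectic $E$ together with a $k$-dimensional subspace $U\subset H^0(E)$. It is proper by Lemma \ref{lem:basic}. We recall Mukai's description \cite{Muk}. For $m\gg0$, the bundles
\[F_1=f_*E(m\sigma),\qquad F_2=f_*\big(E/E(-m\sigma)\big)\]
are Lagrangian in $f_*(E(m\sigma)/E(-m\sigma))$, and their fibrewise intersection is $H^0(E)$. So $G$ is cut out in the Grassmann bundle $\mathrm{Gr}=\mathrm{Gr}(k,F_2)$ by the condition $U\subset F_1$.

In the universal situation this condition defines a regular embedding. Let $\mathcal N$ be the pullback of its normal bundle. The normal cone of $G$ lies in $\mathcal N$, and
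\[[G]^\vir=0^!_{\mathcal N}[C_{G/\mathrm{Gr}}]\]
has relative dimension $0$ over $S_1$. Let $\Ob$ be the cokernel of $T_{\mathrm{Gr}/S_1}\to\mathcal N$. It is a quotient of the cokernel of the dual Petri map $R^1f_*\mathcal End_0E\to\Sym^2R^1f_*E$. Away from the Mukai--Petri locus and $\Delta_0$, the map $G\to S_1$ is \'etale and $U=H^0(E)$.

In the universal situation, $c_1(U^\vee)=p_1$ away from the locus $\dim F_1\cap F_2>k$. That locus has codimension $k+1\geq2$ in the locus $\dim F_1\cap F_2\geq k$. Hence
\begin{equation}\label{eq:Up}
\pi_*\big(c_1(U^\vee)\cap[G]^\vir\big)=\pi_*\big(p_1\cap[G]^\vir\big).
\end{equation}
Finally, $f_*\Sym^2E$ is a vector bundle of rank $3g-3$ on $G$. Grothendieck--Riemann--Roch gives $f_*\ch_2(E\otimes\omega^{-1/2})=\lambda-\delta/4-2p_1$, and then
\begin{equation}\label{eq:KM}
c_1(f_*\Sym^2E)=3\lambda+4f_*\ch_2(E\otimes\omega^{-1/2})=7\lambda-\delta-8p_1.
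\end{equation}

\section{Effectivity}\label{sec:eff}

\begin{lemma}\label{lem:nef}
Let $T$ be a smooth projective curve mapping to the fibre of $G$ over a curve $C$. Every line bundle quotient $Q$ of $\Ob|_T$ has non-negative degree.
\end{lemma}
\begin{proof}
By duality, the quotient gives a non-zero symmetric section $s$ of $(E\boxtimes E)\otimes Q$ on $T\times C\times C$ which vanishes along the diagonal of $C\times C$. Contracting with the symplectic form, we get sections
\[\tr\big(s(z_1,z_2)s(z_2,z_3)\cdots s(z_m,z_1)\big)\in H^0(T,Q^m)\otimes H^0(C,\omega)^{\otimes m},\qquad m\geq1.\]
It suffices to show that one of them is non-zero.

Suppose they all vanish, and fix a general point of $T$. Let $W\subset H^0(E)$ be the smallest subspace with $s\in\Sym^2W$, so that $s\colon W^\vee\to W$ is invertible. For a smooth point $z\in C$, let $b_z\colon W\to W^\vee$ be the form $(v,w)\mapsto v(z)\wedge w(z)$. Up to sign, the sections above take the values $\tr(sb_{z_1}\cdots sb_{z_m})$. Thus every element of the non-unital algebra generated by the $sb_z$ has trace zero.

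Such an algebra is nilpotent, so it kills some $v\neq0$. Then $v\wedge w=0$ for all $w\in W$, and $W$ consists of sections of a rank one subsheaf. Since $s$ is a quadratic relation among them, this contradicts Lemma \ref{lem:basic}.
\end{proof}

\begin{proposition}\label{prop:eff}
Let $K=(k-7)p_1+7\lambda-\delta$. Then $\pi_*(K\cap[G]^\vir)$ is the pullback of an effective $\BQ$-divisor on $S$, supported on the Mukai--Petri locus and $\Delta_0$.
\end{proposition}
\begin{proof}
Write $[G]^\vir=\sum_i m_i\,0^!_{\mathcal N}[C_i]$, where the $C_i$ are the components of the normal cone and $m_i>0$. Components lying over a locus of codimension at least $2$ do not contribute.

By \cite{Te}, the components dominating $S_1$ contribute the fundamental class of the closure of the generic fibre of $G$. Consider the normalization of this closure. There $\det\mu_E$ is generically non-zero, and by \eqref{eq:KM} its divisor has class
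\[7\lambda-\delta-8p_1+(k+1)c_1(U^\vee).\]
In codimension one we have $f_*E=U$ and $R^1f_*E/\text{torsion}=U^\vee$. So $2p_1-2c_1(U^\vee)$ is the effective divisor defined by the torsion of $R^1f_*E$. Hence $K$ is effective on the normalization, with the required support.

Suppose now that $C_i$ lies over a divisor $D\subset S_1$. It contributes a multiple of $D$. The coefficient is a positive combination of numbers $\deg(K\cap0^!_{\mathcal N}[C'])$, where $C'$ is a component of a general fibre of $C_i\to D$. Choose a projective variety $Y$, generically finite over the support of $C'$, on which $\Ob/\text{torsion}$ is a vector bundle $\mathcal Q$. This bundle is nef by Lemma \ref{lem:nef}.

The normal cone is invariant under translation by $T_{\mathrm{Gr}/S_1}$ \cite[Lemma 3.2]{BeF}. So the strict transform of $C'$ in $\mathcal N|_Y$ is invariant under the kernel of $\mathcal N\to\mathcal Q$. It is therefore the preimage of a cone $C''\subset\mathcal Q$, of dimension $\operatorname{rk}\mathcal Q+1$. On this fibre $K=(k-7)p_1$ is semiample, and a general member of a multiple of $K$ cuts $C''$ in a cone of dimension $\operatorname{rk}\mathcal Q$.

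In a nef bundle, a cone of dimension equal to the rank has non-negative intersection with the zero section (\cite{FL}, \cite[Theorem 8.2.1]{Laz}). So the coefficient of $D$ is non-negative.

All the divisors obtained lie over a proper closed subset of $S$. As $S_1\to S$ has irreducible fibres, they are pulled back from $S$.
\end{proof}

\section{Hecke modifications and integrals on compactified Jacobians}\label{sec:jac}

Let $J\to S_1$ be the compactified Jacobian of rank one sheaves of Euler characteristic $-n$, and let $L$ be the universal sheaf, trivialized along $\sigma$. The total space $J$ is smooth. The locus $Z\subset J$ of non-locally free sheaves has codimension $2$, and its fibres over $\Delta_0$ are the Jacobians of the normalizations.

The space $Y=\operatorname{Proj}\Sym L$ is a small resolution of $\mathcal C\times_{S_1}J$. The map $\varphi\colon Y\to J$ is a family of semistable curves, and $\CL=\CO_Y(1)$ has degree $1$ on their exceptional components. Put $t=c_1(\CL)$, $z=t-\omega/2$, and
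\[a_j=-j!\,\ch_j(Rf_*L),\qquad b_j=\varphi_*(z^j\omega),\qquad c_{j,m}=\varphi_*(t^j\omega^m).\]
For a class $F$ on $J$, let $\langle F\rangle$ be the part of codimension $\leq1$ of its pushforward to $S_1$, modulo $\psi$.

Twisting by $\CO(\sigma)$ identifies the spaces $J$ for all $n$. Modulo $\psi$, it preserves the $a_j$ with $j\geq1$ and the $c_{j,m}$ with $m\geq1$. We give these generators \emph{weights} $j+1$ and $j$, respectively.

\subsection{Vanishing in low weight}

\begin{lemma}\label{lem:van}
If $F$ is a monomial of weight $w<2g$, then $\langle F\rangle=0$.
\end{lemma}
\begin{proof}
The space $Y$ parametrizes surjections $L\to\CO_x$. Sending a surjection to its kernel defines the Hecke map $\eta\colon Y\to J$. On a general fibre of $\eta$, the class $t$ has degree $(\deg L-1)+(2-2g)-1$. Here the last term comes from the trivialization along $\sigma$. Hence
\[\varphi_*t-\eta_*t=2g.\]

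Passing to the kernel subtracts $\CL\otimes\omega^i$ from $Rf_*(L\otimes\omega^i)$. Restoring the trivialization twists by the divisor $\{x=\sigma\}$, on which $\CL$ is trivial. Therefore, modulo $\psi$ and classes annihilated by $t$,
\[\eta^*a_j=a_j+t^j,\qquad\eta^*c_{j,m}=c_{j,m}-\big((t+\omega)^j-t^j\big)\omega^{m-1}.\]
By Grothendieck--Riemann--Roch, $\varphi_*t^{j+1}$ equals $-(j+1)a_j$ up to terms of lower weight and \emph{nodal terms}, pushed forward from the nodes of $\varphi$. It follows that
\[\varphi_*(t\cdot\eta^*F)=(\varphi_*t-w)F+(\text{lower weight})+(\text{nodal terms}).\]

We claim that the nodal terms do not contribute to $\langle-\rangle$. Over a point of $\Delta_0$, the locus of nodes is a $\BP^1$-bundle over a Jacobian, the projectivization of a sum of two numerically trivial line bundles. Its hyperplane class $\xi$ has $\xi^2=0$ in cohomology. On this bundle, $t$ and the cotangent lines at the node are multiples of $\xi$, and all generators of positive codimension except $a_1$ vanish. So a nodal term can contribute only through $a_1^g\,\varphi_*t^2$ or $a_1^{g-1}\varphi_*t^3$. Both have weight greater than $2g$, so neither occurs.

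The two projections from $Y$ commute with the maps to $S_1$, so $\langle\varphi_*(t\cdot\eta^*F)\rangle=(\eta_*t)\langle F\rangle$. Hence $(2g-w)\langle F\rangle$ is a combination of brackets of lower weight, and we conclude by induction.
\end{proof}

\subsection{The remaining integrals}

Let $u$ be a variable, and let $w_i$ be the Chern roots of $-Rf_*L$, shifted by $u$. This means that, for a function $V$ with derivatives $V_j=V^{(j)}(u)$,
\[\textstyle\sum_iV(w_i)=nV(u)+\sum_{j\geq1}V_j\,a_j/j!.\]
Define
\[\mathsf E=\exp\big(-\varphi_*(\omega\log(1+z/u))\big)\Big(1+\frac{[Z]}{4u^2}\Big).\]

\begin{proposition}\label{prop:jac}
We have
\[\Big\langle\mathsf E\,\exp\sum_iV(w_i)\Big\rangle=e^{nV(u)}\Big(V_1^g+\frac\kappa{24}\,\mathsf A(V_1,V_2,V_3)+\frac\delta{24}\,\mathsf B(V_1,V_2,V_3)\Big),\]
where
\begin{align*}
\mathsf A&=V_1^{g+1}-12u^{-1}V_1^{g-2}V_2-3V_1^{g-2}V_3+5V_1^{g-3}V_2^2,\\
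\mathsf B&=-V_1^{g+1}+6u^{-2}V_1^{g-1}+V_1^{g-2}V_3-V_1^{g-3}V_2^2.
\end{align*}
\end{proposition}
\begin{proof}
Poincar\'e's formula gives $\langle a_1^g\rangle=g!$ and $\langle[Z]a_1^{g-1}\rangle=(g-1)!\,\delta$. No other monomial containing $[Z]$ contributes. The duality $L\mapsto L^D$ fixes $a_1$ and changes the signs of $a_2$ and $b_1$, so $\langle a_1^{g-1}a_2\rangle=\langle a_1^gb_1\rangle=0$. By Lemma \ref{lem:van}, it remains to find
\[X_1=\frac{\langle a_1^{g+1}\rangle}{(g+1)!},\qquad X_2=\frac{\langle a_1^{g-2}a_3\rangle}{3\,(g-2)!},\qquad X_3=\frac{\langle a_1^{g-3}a_2^2\rangle}{8\,(g-3)!},\]
and the brackets of $a_1^{g-2}a_2b_1$, $a_1^{g-1}b_1^2$ and $a_1^{g-1}b_2$.

The Chern classes of $-Rf_*L$ are
\[c_m=\frac{a_1^m}{m!}-\frac{a_1^{m-2}a_2}{2\,(m-2)!}+\frac{a_1^{m-3}a_3}{3\,(m-3)!}+\frac{a_1^{m-4}a_2^2}{8\,(m-4)!}+\cdots.\]
We apply Porteous' formula in degrees $-1$, $0$ and $1$. It shows that $c_{g+1}=0$, that $c_g$ is the section $L=\CO$, and that $c_{g-1}$ is the image of $\mathcal C$ under the Abel map $x\mapsto I_x^\vee$.

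On the section we have $a_1=-\lambda$ and $b_1=-\kappa/2$. On $\mathcal C$, modulo $\psi$,
\[a_2=2\lambda[\sigma]-\omega^2,\qquad b_1=\omega-(2g-2)[\sigma]-\kappa/2,\qquad b_2=\kappa[\sigma]-2\omega^2,\]
up to codimension two classes from the base. Pushing forward $c_{g+1}$, $c_ga_1$ and $c_{g-1}a_2$ gives
\[X_1+X_2+X_3=0,\quad(g+1)X_1+(g-2)X_2+(g-3)X_3=-\lambda,\quad-4X_3=2\lambda-\kappa.\]
Thus $24(X_1,X_2,X_3)=(\kappa-\delta,\ 2\delta-6\kappa,\ 5\kappa-\delta)$. Pushing forward $c_gb_1$, $c_{g-1}b_1^2$ and $c_{g-1}b_2$ gives
\[\langle a_1^{g-2}a_2b_1\rangle=(g-2)!\,\kappa,\qquad\langle a_1^{g-1}b_1^2\rangle=-\langle a_1^{g-1}b_2\rangle=(g-1)!\,\kappa.\]
Since $\mathsf E=1-b_1/u+(b_1^2+b_2)/2u^2+[Z]/4u^2+\cdots$, the formula follows.
\end{proof}

\section{Wall-crossing for symplectic pairs}\label{sec:wc}

Let $\mathfrak P$ be the stack of symplectic sheaves $E$ with a line $H\subset H^0(E)$, and put $h=c_1(H)$. For a non-zero section, the map $\mathfrak{sp}(E)\to E$ has torsion cokernel, so it is surjective on $H^1$. As $\mathfrak B$ is smooth, this shows that $\mathfrak P$ is smooth.

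For $\alpha>0$, a pair is $\alpha$-semistable if every rank one subsheaf $L$ has $\chi(L)\leq\alpha$, and $\chi(L)\leq-\alpha$ whenever $H\subset H^0(L)$. This is a variation of GIT quotients \cite{Th1,He}. By Section \ref{sec:sympl}, the semistable locus $P_\alpha$ is a smooth Deligne--Mumford stack, proper over $S_1$, whenever $\alpha\notin\mathbb Z$. It is empty for $\alpha>g-1$.

\subsection{The degeneracy class}

Let $\tau$ be the Schur function of the staircase $(k-1,k-2,\ldots,1)$. It is a polynomial in the odd power sums.

Consider the Lagrangians $F_1/H$ and $F_2/H$ in $H^\perp/H$. The locus where they meet in dimension at least $k-1$ has virtual class
\[\Gamma=2^{k-1}\tau(p_1+h,\ p_3+h^3,\ \ldots),\]
the Schur $Q$-function of the staircase \cite{PR}. On $P_{1/2}$ the sheaf $E$ is semistable. By Lemma \ref{lem:basic}, the standard resolution of this locus is then the bundle of lines $\BP(U)\to G$. So $\Gamma$ is the pushforward to $P_{1/2}$ of the flat pullback of $[G]^\vir$.

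Write $k=2\nu+\epsilon$ with $\epsilon\in\{0,1\}$, and write $u^2$ for $\ch_2(E|_\sigma)$. Put
\[I=(-h)^\epsilon(h^2-u^2)^\nu,\qquad I'=(-h)^{\epsilon+1}(h^2-u^2)^{\nu-1}.\]
Along $\BP(U)\to G$, these classes push forward to $c_1(U^\vee)$ and $1$. Let $N$ be the degree of $G$ over $S_1$. By \eqref{eq:Up},
\begin{equation}\label{eq:pairs}
N=\pi_*\big(I'\,\Gamma\cap[P_{1/2}]\big),\qquad\pi_*\big(p_1\cap[G]^\vir\big)=\pi_*\big(I\,\Gamma\cap[P_{1/2}]\big).
\end{equation}
The factors $h^2-u^2$ are chosen so that many walls contribute zero.

\subsection{The contribution of a wall}

We use the usual wall-crossing formula, obtained by localization on the master space of \cite{Th2}. For a class $F$ on $\mathfrak P$, it states that the integral over $P_{n-1/2}$ minus the integral over $P_{n+1/2}$ is $\Res_h\int F/e(\mathsf N)$. The last integral is over the fixed locus on the wall, and $\mathsf N$ is its normal bundle.

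At $\alpha=n$, the fixed pairs are $E=L\oplus L^D$ with $\chi(L)=-n$ and $H\subset H^0(L)$. They form the relative Hilbert scheme of $g-1-n$ points, which is the projectivization of $Rf_*L$ over $J$. We let $u=c_1(L|_\sigma)$; modulo $\psi$, this agrees with the previous notation. Then $p_j=\sum_iw_i^j$, and pushing forward to $J$ amounts to multiplying by $\prod_i(w_i-h)$ and taking $\Res_{u=h}$.

In $K$-theory,
\[\mathsf N=Rf_*(L^D)\otimes H^{-1}+T_2+T_{-2},\]
where $T_{\pm2}$ are the moving parts of the tangent complex of $\mathfrak B$. By Serre duality, the first summand has Euler class $(-1)^n\prod_i(w_i+h)$.

The complex $T_2$ classifies symplectic extensions of $L^D$ by $L$. For $i=0,1$, the space $\mathrm{Ext}^i(L^D,L)$ is dual to $H^{1-i}(L^D\otimes L^D)$, and symplectic extensions correspond to the symmetric part. So $T_2^\vee=Rf_*\Sym^2L^D$, and likewise $T_{-2}^\vee=Rf_*\Sym^2L$.

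The exceptional curves of $Y$ have normal bundle $\CO(-1)^2$ transversally to $Z$. Hence $\CL^2$ and $\CL^{-2}\omega^2$ push down to $\Sym^2L$ and $\Sym^2L^D$. The only higher direct image is $R^1$ of the latter, which is a numerically trivial line bundle on the fibres of $Z$. For our purposes, therefore,
\[T_{-2}^\vee=R\varphi_*\CL^2,\qquad T_2^\vee=R\varphi_*(\CL^{-2}\omega^2)+[\CO_Z].\]

Now apply Grothendieck--Riemann--Roch. The even part of the Todd class, which includes all nodal terms, cancels between the two weights. Its odd part is $-\omega/2$. Since $c_2(\CO_Z)=-[Z]$, we obtain
\[e(T_2+T_{-2})^{-1}=(-1)^{g-1}(2u)^{2-2g}\,\mathsf E.\]

To state the result, let $\mathcal D=n+x_1\partial_u+x_2\partial_u^2+x_3\partial_u^3$ and $\partial_i=\partial/\partial x_i$. Put
\[\Phi_n=\exp\Big(\mathcal D\log\frac{u-h}{u+h}\Big)\cdot\tau\big(\mathcal Du+h,\ \mathcal Du^3+h^3,\ \ldots\big).\]
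For a polynomial $R$ in the $\partial_i$, with coefficients rational in $u$ and $h$, define
\[\mathsf W_n(R)=(-1)^{g-1-n}\,2^k\Res_{u=1}\ (2u)^{2-2g}\,(R\,\Phi_n)\big|_{x=0,\ h=1}.\]

\begin{proposition}\label{prop:wc}
Let
\[N_n=\mathsf W_n(I'\partial_1^g),\quad A_n=\mathsf W_n\big(I\,\mathsf A(\partial_1,\partial_2,\partial_3)\big),\quad B_n=\mathsf W_n\big(I\,\mathsf B(\partial_1,\partial_2,\partial_3)\big).\]
Then
\[N=\sum_{n=1}^{g-1}N_n,\qquad\pi_*\big(p_1\cap[G]^\vir\big)=\frac1{24}\sum_{n=1}^{g-1}(A_n\kappa+B_n\delta).\]
\end{proposition}
\begin{proof}
By homogeneity, we may take the residue in $h$ by setting $h=1$. Recall the factor $2$ in $\pi_*$. The wall $n$ then contributes
\[(-1)^{g-1-n}\,2^k\Res_{u=1}\ (2u)^{2-2g}\,I\,\Big\langle\mathsf E\prod_i\frac{w_i-h}{w_i+h}\cdot\tau(p_j+h^j)\Big\rangle\]
to the second integral in \eqref{eq:pairs}, and similarly with $I'$ to the first. The class multiplying $\mathsf E$ is a combination of Taylor coefficients in the $v_j$ of $\exp\sum_iV(w_i)$, for
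\[V(u)=\log\frac{u-h}{u+h}+\sum_jv_ju^j.\]
Now apply Proposition \ref{prop:jac}, and note that $\partial_ie^{\mathcal DV}=V_i\,e^{\mathcal DV}$.
\end{proof}

\section{Evaluation and proofs of the main results}\label{sec:eval}

\subsection{The contributing walls}

The exponential in $\Phi_n$ contains the factor $(u-h)^n$. So there is no pole for $n>g-\nu$. In general, the residues involve $\tau$ only to order $g-\nu-n$ around the point $(1,\ldots,1)$ with $r=n+1$ entries.

The binomial expansion of a Schur function at that point is
\begin{equation}\label{eq:binom}
s_\gamma(1+v_1,\ldots,1+v_r)=\sum_{\beta\subset\gamma}s_\beta(v)\,\frac{f^{\gamma/\beta}}{|\gamma/\beta|!}\prod_{\square\in\gamma/\beta}\big(r+c(\square)\big),
\end{equation}
where $f^{\gamma/\beta}$ counts standard tableaux and $c(\square)$ is the content. It is polynomial in $r$, and so it holds for virtual bundles.

A term is non-zero only if $\beta$ contains all boxes of content $-r$. For the staircase this forces $|\beta|\geq j(r+j)$, where $j=\lfloor(k-r)/2\rfloor$. In both of our cases, $j(r+j)>g-\nu-n$ for $1\leq n\leq k-5$. So only the walls $k-4\leq n\leq g-\nu$ contribute.

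\subsection{The residues}

The remaining residues are Taylor coefficients of explicit rational functions. Their exact values are as follows.

\begin{center}\scriptsize
\begin{tabular}{r|r|r|r}
\multicolumn{4}{c}{$g=23$, $k=11$}\\
$n$&$N_n$&$A_n$&$B_n$\\\hline
18&$123175694321702400$&$0$&$0$\\
17&$-633337526495628300$&$-144896408275752600$&$107503786785235800$\\
16&$1387400982811059200$&$660340910859909120$&$-494313443443353600$\\
15&$-1687794939755020700$&$-1256370312921592440$&$949419371804328360$\\
14&$1245568574619578880$&$1292472963136729088$&$-986552082347855872$\\
13&$-571711308875731904$&$-777704152498933112$&$599981254272553000$\\
12&$160735014868471296$&$276170745477291008$&$-215480746035586048$\\
11&$-26132043118152159$&$-55370036092023506$&$43723599770442382$\\
10&$2161618199882240$&$5560593120906240$&$-4447393539978240$\\
9&$-66066942800551$&$-204304366566430$&$165654110659670$\\
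8&$83680256$&$314214400$&$-281139200$\\
7&$282970610$&$1246525476$&$-1095958380$\\\hline
sum&$11268$&$707244$&$-652128$
\end{tabular}

\bigskip
\begin{tabular}{r|r|r|r}
\multicolumn{4}{c}{$g=27$, $k=12$}\\
$n$&$N_n$&$A_n$&$B_n$\\\hline
21&$-29309326650180702720000$&$0$&$0$\\
20&$172683985828975164961875$&$31036892290485020088750$&$-24433298186126505176250$\\
19&$-443961914564522901888000$&$-164855848319538564096000$&$130691934312628423680000$\\
18&$653751351551999871339750$&$376744570432786274476500$&$-300857192442074308513500$\\
17&$-608438890528061929190400$&$-484545580563724854681600$&$389895016652078367744000$\\
16&$372590557520369364918300$&$385171942627409123197800$&$-312391734709856549751000$\\
15&$-151541755661387017538560$&$-195653576114538010746880$&$159991639735964407930880$\\
14&$40368634208829388208825$&$63442213976757103135810$&$-52322050109525381981750$\\
13&$-6775174693169438123008$&$-12732286937619115057152$&$10593532398056621236224$\\
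12&$665048687277087612317$&$1475893172737914535858$&$-1239216630175349276918$\\
11&$-33113991482638310400$&$-86029810135833354240$&$72917521149475381248$\\
10&$598292392974762720$&$1809249410134310340$&$-1548545784289674396$\\
9&$-518587130880$&$-1880040284160$&$1720125972480$\\
8&$-520634440920$&$-2148965207240$&$1944785564392$\\\hline
sum&$2461619$&$186317786$&$-176864590$
\end{tabular}
\end{center}

\subsection{A recursion for the tables}

The tables can be checked by expanding $\Phi_n$ directly. We obtained them by the following shorter procedure.

By homogeneity, set $u=1$ instead of $h=1$. Substitute $h=(1-y)/(1+y)$, and put $q=1/(1-h^2)$. Define $\rho_{a,i}$ by
\[(1+y)^{k-1}\,\tau(p_j=n+2jx+h^j)=\sum_{a,i}\rho_{a,i}\,y^ax^i/i!.\]
For a function $F$ of $h$, the number $[F]_j=\mathsf W_n(IF\partial_1^j)$, with the integrand homogenized by a power of $u$, is the coefficient of $y^{j-1-\nu-n}$ in
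\[(-1)^{g-1-\nu-n}\,2^{k+2\nu+3-2g-j}\,\frac{(-h)^\epsilon F}{(1+y)^{k+2\nu+1}}\sum_{a,i}\binom ji(1-y^2)^{j-i}\rho_{a,i}\,y^{a+i}.\]

The staircase has no border strip of even length. So $\tau$ satisfies the constraints
\[\Big(\sum_i(i+2j)\,p_i\frac\partial{\partial p_{i+2j}}+\frac12\sum_{a+b=2j}ab\,\frac{\partial^2}{\partial p_a\partial p_b}\Big)\tau=0\qquad(j\geq1;\ i,a,b\text{ odd}).\]
Summing them against $h^{2j}$ and using Euler's identity gives
\[\big(a(a+n)-i\big)\rho_{a,i}=\big((k-a)(n+a-k)+i\big)\rho_{a-1,i}+i\,(M_a+M_{a-2}),\]
where $M_a=(a+1)\rho_{a+1,i-1}-(k-1-a)\rho_{a,i-1}$.

The initial value $\rho_{0,0}=\tau(p_j=n+1)$ is given by the hook content formula. The only other value needed is $\rho_{1,n+1}$ for $n=k-3$ and $n=k-4$. By \eqref{eq:binom}, it is $-2^{\binom k2}$ and $2^{\binom{k-1}2}$, respectively.

The same constraints, summed against $u^{2j}$, eliminate $\partial_2$ and $\partial_3$ after integration by parts in $h$:
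\begin{align*}
j[q^c\partial_2]_{j-1}&=(3g-2-2c-j)[q^c]_j-2(\nu-c)[q^{c+1}]_j-n[q^c]_{j+1},\\
j[\partial_2+\partial_3]_{j-1}&=-2[1]_{j+2}-2n[\partial_2]_j+4[hq]_{j+1}-4(k-1)[q]_j+8(\nu-1)[q^2]_j,\\
j[\partial_2^2]_{j-1}&=(3g-4-j)[\partial_2]_j-2\nu[q\partial_2]_j-[\partial_3]_j-n[\partial_2]_{j+1}.
\end{align*}
Finally, $N_n=[hq]_g$ and
\begin{align*}
A_n&=[1]_{g+1}-12[\partial_2]_{g-2}-3[\partial_3]_{g-2}+5[\partial_2^2]_{g-3},\\
B_n&=-[1]_{g+1}+6[1]_{g-1}+[\partial_3]_{g-2}-[\partial_2^2]_{g-3}.
\end{align*}

For example, take $g=23$ and $n=17$. Then $(\rho_{0,0},\rho_{1,0},\rho_{0,1})=2^{45}c\,(9,35,55)$ with $c=2337038843157300$. The formulas give $(N_n,A_n,B_n)=c\,(-271,-62,46)$.

\subsection{Proof of Theorem \ref{B}}

By \cite{Te}, the general fibre of $G$ is reduced and has $U=H^0(E)$. So the number of bundles is $N$, which is read off from the tables. Since $\kappa=12\lambda-\delta$, Proposition \ref{prop:wc} gives
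\[\pi_*\big(p_1\cap[G]^\vir\big)=\begin{cases}353622\,\lambda-\frac{113281}2\,\delta&\text{if }g=23,\\[2pt]93158893\,\lambda-15132599\,\delta&\text{if }g=27.\end{cases}\]
Multiplying by $k-7$ and adding $N(7\lambda-\delta)$ yields the stated classes. They are effective by Proposition \ref{prop:eff}.\qed

\begin{remark}
For $(g,k)=(13,8)$, where $N=3$ by \cite{FJP2}, the same residues give the class $54\lambda-8\delta_0$. Its slope $27/4$ differs from the value $4109/610$ stated in \cite{FJP2}, which was obtained by another method. We use neither number.
\end{remark}

\subsection{Proof of Theorem \ref{A}}

Remove $\Delta_0$ from the divisor of Theorem \ref{B}, and let $D\equiv a\lambda-\sum_ib_i\delta_i$ be the closure of what remains. Removing $\Delta_0$ can only increase $b_0$. So $a/b_0\leq746682/118915$ for $g=23$, and $a/b_0<6.18277$ for $g=27$.

By \cite[Corollary 1.2]{FP}, the closure of an effective divisor with $a/b_0\leq6.9$ satisfies $b_i\geq b_0$ for $1\leq i\leq11$. This proves the theorem for $g=23$.

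For $g=27$, rescale $D$ so that $b_0=1$. The Brill--Noether class
\[D'=\frac{45}7\lambda-\delta_0-\sum_{i\geq1}\frac{3i(27-i)}{14}\,\delta_i\]
is effective \cite{EH1}. Its boundary coefficients are all at least $1$, and they are at least $270/7$ for $i=12,13$. Since $b_{12},b_{13}\geq0$, all boundary coefficients of $\frac{263}{270}D+\frac7{270}D'$ are at least $1$. Its slope is therefore at most $(263\cdot6.18277+45)/270<6.1892$.\qed

\end{document}
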